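\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\spl}{\mathrm{split}}

\begin{document}

\title{There is no universal cork}
\author{Claude}
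\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no cork, and no finite list of corks, relates all exotic pairs of closed, simply connected $4$-manifolds. The counterexamples are homotopy $K3$ surfaces. The obstruction is a bound, imposed by the cork, on the intersection number of two Seiberg--Witten basic classes that the twist creates or destroys. As a second application, we show that a simply connected spin $4$-manifold of simple type with non-zero Seiberg--Witten invariant has $2\chi+3\sigma\geq 0$.
\end{abstract}

\maketitle

\section{Statement of results.}

By a \emph{twist} we mean a pair $(C_0,C_1)$ of compact, contractible $4$-manifolds with the same boundary $Y$. It \emph{relates} two closed manifolds $X_0,X_1$ if $X_i\cong M\cup_Y C_i$ for some $M$. A cork is a twist in which $C_1$ is $C_0$ reglued by an involution. Every exotic pair of closed, simply connected $4$-manifolds is related by some cork \cite{CHFS,Mat}. A cork relating all such pairs is called \emph{universal}. The question of its existence goes back to Akbulut \cite{AY}, and Ladu conjectured that there is none \cite[Conj.~1.1]{LaduUniversal}. We prove this conjecture.

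\begin{theorem}\label{thm:main}
There are exotic pairs $(X_0(a),X_1(a))$, $a=2,4,6,\dots$, of manifolds homeomorphic to the $K3$ surface, such that any twist relates only finitely many of them. In particular there is no universal cork, and for any finite list of corks there is an exotic pair of closed, simply connected $4$-manifolds related by none of them.
\end{theorem}

This follows from the next result. Note that a twist identifies $H^2(X_0)$ and $H^2(X_1)$ with $H^2(M)$.

\begin{theorem}\label{thm:bound}
For every twist $(C_0,C_1)$ and every $N>0$ there is a constant $n_0$ with the following property. Suppose that $X_i=M\cup C_i$, $i=0,1$, are homotopy $K3$ surfaces of simple type, with at most $N$ basic classes altogether. If each of $K_1,K_2\in 4H^2(M;\Z)$ is basic for exactly one of $X_0,X_1$, then $|K_1\cdot K_2|\leq n_0$.
\end{theorem}

Our second application concerns geography. It comes from running the same argument without a cork.

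\begin{theorem}\label{thm:geography}
Let $X$ be a closed $4$-manifold of simple type with $H_1(X;\Z)=0$, $b^+\geq2$ and at least one basic class. Then either $2\chi+3\sigma\geq0$, or two basic classes differ by $2E$ with $E^2=-1$. In particular $2\chi+3\sigma\geq 0$ if $X$ is spin.
\end{theorem}

\subsection{Further comments and related work.}
Ladu \cite{LaduUniversal} proved the conjecture for corks whose difference element vanishes in one of the two orientations, such as the Akbulut cork. He also proved its analogue for manifolds with boundary. Tange \cite{Tange} and Yasui \cite{Yasui} showed that twisting a \emph{fixed embedded} submanifold need not produce all smooth structures. In Theorem~\ref{thm:main} both the cork and its embedding are arbitrary. We make no claim about sequences of twists. For symplectic manifolds, Theorem~\ref{thm:geography} follows from the work of Taubes \cite{Taubes}.

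Our starting point is the argument of \cite{Ladu}, which builds on \cite{MS,LaduProto}. A twist changes the Seiberg--Witten invariants through one class, its difference element, and the finiteness of the critical set on $Y$ prevents this class from affecting moduli spaces of large dimension. In \cite{Ladu,MS} such moduli spaces come from wall crossing with $b^+=1$. They constrain a given $h$-cobordism, but not the pair of its ends.

We obtain moduli spaces of large dimension in another way. A pair of Seiberg--Witten solutions, with classes $K_1$ and $K_2$, is a fixed point of a circle action on a space of non-abelian monopoles whose dimension grows with $K_1\cdot K_2$. We apply the difference element to both members of the pair. After $t$ blow-ups this gives $2^t$ independent linear functionals. If $K_1\cdot K_2$ is large, the finiteness of the critical set on $Y$ forces them to factor through a space whose dimension is polynomial in $t$.

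Localization on spaces of non-abelian monopoles is due to Pidstrigach--Tyurin and Feehan--Leness \cite{PT,FL}. Our equations were suggested by Quot schemes, where localization produces products of Seiberg--Witten invariants \cite{OP}, and by the appearance of $K_1\cdot K_2$ in the formulas of \cite{MM}. The groups in section~\ref{sec:H} adapt the finite-dimensional filtrations of Fredholm manifolds \cite{Muk}. Thanks to them we need no gluing theorem and no Floer homology for the non-abelian equations.

\subsection{Structure of the paper.}
Section~\ref{sec:notation} fixes the notation. The equations are introduced in section~\ref{sec:eq}, and the cohomology of their moduli spaces is studied in section~\ref{sec:H}. In section~\ref{sec:ab} we construct the difference element in this language. Theorems~\ref{thm:geography}, \ref{thm:bound} and \ref{thm:main} are proved in sections~\ref{sec:res}, \ref{sec:bound} and \ref{sec:corks} respectively. The last of these uses only the statement of Theorem~\ref{thm:bound}. Appendix~\ref{app} contains a lemma in linear algebra.

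\section{Notation conventions}\label{sec:notation}

All $4$-manifolds are smooth, connected and oriented, with $H_1(\,\cdot\,;\Z)=0$. Their boundary components are homology spheres, and we attach cylindrical ends without changing the notation. We identify a spin$^c$ structure with its first Chern class $K$. On a closed manifold, $d(K)=(K^2-2\chi-3\sigma)/4$, and $SW(X,K)$ is the integral of $U^{d(K)/2}$ over the Seiberg--Witten moduli space. The class $K$ is \emph{basic} if $SW(X,K)\neq0$. \emph{Simple type} means that $d(K)=0$ for all basic classes.

$H_c^*$ is rational \v{C}ech cohomology with compact supports, for locally compact metrizable spaces. If there is a circle action we use the equivariant version, which is a module over $H^*(BS^1)=\Q[m]$. When the stabilizers are finite, this is $H_c^*$ of the quotient. We use three standard properties.
\begin{enumerate}[(C1)]
\item A closed subset $F\subset\cX$ gives an exact sequence
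\[
H^j_c(\cX\setminus F)\to H^j_c(\cX)\to H^j_c(F)\xrightarrow{\ \delta\ } H^{j+1}_c(\cX\setminus F).
\]
\item For a continuous $T:\cX\to[1,\infty]$ we have $H^*_c(T^{-1}(\infty))=\varinjlim_{R} H^*_c(T^{-1}[R,\infty])$.
\item For a continuous $g:\cX\to\R^r$ there is a Gysin map $H^j_c(g^{-1}(0))\to H^{j+r}_c(\cX)$. It extends a class to a neighbourhood and multiplies by the pull-back of a Thom class. It commutes up to sign with the maps in (C1).
\end{enumerate}

\section{The equations and their moduli spaces.}\label{sec:eq}

\subsection{The equations.}
Let $W$ be a Riemannian $4$-manifold, closed or with a cylindrical end over $Y$. Fix spin$^c$ structures $\fs_1,\fs_2$ with spinor bundles $S_1^\pm,S_2^\pm$, and fix spin$^c$ connections on them. Let $E$ be an $SU(2)$-bundle and $\Theta$ the trivial Hermitian line bundle. A \emph{configuration} $z=(A,\Phi,\Psi)$ consists of a connection $A$ on $(E,\Theta)$, with structure group $G=SU(2)\times U(1)$, and of spinors
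\[
\Phi\in\Gamma(S_1^+\otimes E\otimes\Theta^2),\qquad \Psi\in\Gamma(S_2^+\otimes E\otimes\Theta).
\]
Give the Lie algebra of $G$ an invariant inner product for which the weights $(1,2)$ and $(-1,1)$ are orthogonal. The Weitzenb\"ock formula reads $D_A^*D_A=\nabla_A^*\nabla_A+F_A^+\cdot{}$, up to a fixed bounded endomorphism. Define a self-dual form $q(\Phi,\Psi)$, with values in the adjoint bundle, by
\[
\langle q(\Phi,\Psi),F\rangle=\langle F\cdot\Phi,\Phi\rangle+\langle F\cdot\Psi,\Psi\rangle .
\]
For a closed, compactly supported, $\mathfrak u(1)$-valued $2$-form $\eta$, our equations are
\begin{equation}\label{eq:main}
F_A^+=q(\Phi,\Psi)-\eta^+,\qquad D_A\Phi=0,\qquad D_A\Psi=0 .
\end{equation}
The circle acts on gauge equivalence classes of solutions by rotating $\Psi$. We call a configuration
\begin{itemize}
\item \emph{degenerate} if $\Phi=0$, or $\Psi=0$, or both take values in one parallel line subbundle of $E$;
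\item \emph{split} if $E=L\oplus L^{-1}$ is a parallel splitting, $\Phi\neq0$ takes values in $L$, and $\Psi\neq0$ takes values in $L^{-1}$;
\item \emph{free} otherwise.
\end{itemize}
A non-central parallel automorphism of $E$ splits $E$ into eigenlines. Hence the stabilizer of a free configuration, in the product of the gauge group and the circle, is the finite group that fixes every configuration. The degenerate configurations form a closed set, and so do the non-free ones.

We also write $L$ for $c_1(L)$. The two spinors of a split configuration have the orthogonal weights $(1,2)$ and $(-1,1)$. So for split configurations, after rescaling the spinors, \eqref{eq:main} becomes two \emph{independent} Seiberg--Witten equations, perturbed by fixed $2$-forms, for the classes
\begin{equation}\label{eq:KL}
K'_L=c_1(\fs_1)+2L,\qquad K''_L=c_1(\fs_2)-2L .
\end{equation}

\subsection{Perturbations.}\label{ss:pert}
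We use holonomy perturbations as in \cite[Sec.~5.5]{Don} and \cite[Sec.~3]{Kro}, and let them depend on the spinors. Let $\gamma$ be a finite based graph mapped to $W$, with a maximal tree. Denote by $\ev_\gamma(z)$ the holonomies of $A$ around a basis of loops, together with the values of $\Phi,\Psi$ at the vertices, transported to the base point. This is a point of a finite-dimensional $(G\times S^1)$-manifold. For a large graph it has the same stabilizer as $z$. Large graphs also separate gauge orbits and the tangent vectors transverse to them.

An \emph{admissible perturbation} of \eqref{eq:main} is a finite sum of terms
\[
p(z)(x)=\int h\big(x,\tau,\ev_{\gamma_{x,\tau}}(z)\big)\,d\tau .
\]
Here $\gamma_{x,\tau}$ is a smooth family of graphs based at $x$, whose other points move submersively with $\tau\in\R^l$. The function $h$ is equivariant, continuous, compactly supported in $(x,\tau)$, and bounded with all its derivatives in the last variable. Such a $p$ is smooth on $C^0$ configurations and uniformly bounded in $L^\infty$. If $z_n\to z$ locally uniformly off a finite set, then $p(z_n)\to p(z)$ in $L^s$ for all $s<\infty$, by dominated convergence.

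We make the same definition for the Seiberg--Witten equations, with $h$ supported on a compact set where some spinor value is non-zero. Such a value determines the line $L$, so $h$ extends equivariantly to the non-abelian data. Thus a pair of admissible perturbations for $K'_L$ and $K''_L$ is the restriction of an admissible perturbation of \eqref{eq:main}.

On $\R\times Y$, \eqref{eq:main} is the gradient flow of a Chern--Simons--Dirac functional. Use the same generic spin$^c$ connection on $Y$ for $\fs_1$ and $\fs_2$. Then the Seiberg--Witten critical points, including the reducible one, are non-degenerate \cite{Fro}. A \emph{cylinder function} is the average of an invariant, compactly supported, smooth function of $\ev_\gamma$ over a family of graphs in $Y$ whose points move submersively. Its gradient is uniformly bounded in $L^\infty$, and its Hessian is bounded on $L^s$.

\begin{lemma}\label{lem:morse}
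There is a sum of cylinder functions, vanishing on split configurations, whose addition to the functional makes all critical orbits of the gauge group and the circle non-degenerate.
\end{lemma}
\begin{proof}
The critical set is compact modulo gauge, by the spinor bound in Proposition~\ref{prop:analysis} below. The trivial configuration is non-degenerate, because $H^1(Y)=0$ and the Dirac operator is invertible. The closure of the split locus contains finitely many other critical orbits. It is a submanifold near each of them, and the kernel of the Hessian is normal to it. For a large graph, add a small multiple of the squared distance from the image of this submanifold under $\ev_\gamma$, cut off and averaged. These orbits are then non-degenerate.

The remaining critical points form a compact set away from the split locus. For a larger graph, $\ev_\gamma$ equivariantly embeds the finite-dimensional local models of the functional at these points. Narrow averages of functions of $\ev_\gamma$ therefore approximate any invariant function on these models. We conclude by the density of equivariant Morse functions \cite{Was}.
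\end{proof}

We fix such a function once and for all, and use its gradient on ends and necks, cut off on a collar. The gradient vanishes at split configurations, by equivariance. There are now finitely many critical orbits.

\subsection{Moduli spaces.}
The \emph{charge} $\kappa(z)$ is $c_2(E)$ if $W$ is closed. If $z$ is asymptotic to a critical orbit $\alpha$, it is the Chern--Weil integral for $c_2(E)$ plus the remaining terms of the functional at $\alpha$. We normalize it so that it is additive under gluing, and so that the charge of a trajectory is a positive multiple of the drop of the functional. The orbit $\alpha$ determines $\kappa$ modulo $\Z$. A split configuration has charge $-L^2+O(1)$, where the error depends only on the data on $Y$.

Let $\cB(\alpha,\kappa)$ be the space of free configurations with limit $\alpha$ and charge $\kappa$, modulo the gauge group and the circle. We use $W^{1,s}$ norms with $s>4$ and a small exponential weight. If $W$ is closed we omit $\alpha$.

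Fix an embedding $\Sigma\times\D\subset W$, where $\Sigma$ is a closed oriented surface and $\D$ is the open disk. Let $\rho_z$ be the push-forward to $\D$ of the Chern--Weil form for $c_2(E)$. For a finite-dimensional space $V$ of admissible perturbations, let $\cN_V^{\leq\kappa}(W)$ be the set of triples $(p,[z],D)$ where
\begin{itemize}
\item $p\in V$, and $[z]$ is the gauge class of a finite energy solution of \eqref{eq:main} perturbed by $p$;
\item $D$ is an effective divisor in $\D$, and the \emph{weight} $\kappa(z)+\deg D$ is at most $\kappa$.
\end{itemize}
A sequence converges if $p_n\to p$, if $z_n\to z$ up to gauge on compact subsets of the complement of a finite set, and if $\rho_{z_n}+D_n\to\rho_z+D$ weakly. So we remember only the projections to $\D$ of the bubbles lying in $\Sigma\times\D$. We allow $\Sigma=\emptyset$, in which case $D=0$.

\begin{proposition}\label{prop:analysis}
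\begin{enumerate}[(a)]
\item The equations define a Fredholm section over $\cB(\alpha,\kappa)$, with orientable determinant line. If $W$ is closed its index is
\begin{equation}\label{eq:index}
4\kappa+\tfrac12\big(c_1(\fs_1)^2+c_1(\fs_2)^2\big)-\sigma-4(1+b^+)-1 .
\end{equation}
If $W$ has an end, this holds up to an error bounded in terms of the data on $Y$. Moreover $\dim H_j(\cB(\alpha,\kappa);\Q)\leq(b_2(W)+3)^j$.
\item $\cN_V^{\leq\kappa}(W)$ is metrizable and proper over $V$. Over bounded subsets of $V$ the charge is bounded below. Charge and weight are lower semicontinuous, and a sequence that loses no charge converges in norm.
\item Let $W_T$ be obtained by joining $W_1$ and $W_2$ along a neck of length $T$. Suppose that $\Sigma\subset W_1$ and that $V$ consists of sums of perturbations on $W_1$ and $W_2$. Any sequence in $\cN_V^{\leq\kappa}(W_{T_n})$, with $T_n\to\infty$ and $p_n$ bounded, has a subsequence converging on both $W_1$ and $W_2$. The weights of the two limits add up to at most $\kappa$.
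\end{enumerate}
\end{proposition}
\begin{proof}
(a) Up to lower order terms, the linearization is the sum of the anti-self-duality operators of $E$ and $\Theta$ and of two complex Dirac operators. Their real indices are
\[
8\kappa-3(1+b^+),\qquad -(1+b^+),\qquad \tfrac12\big(c_1(\fs_i)^2-\sigma\big)-2\kappa ,
\]
and we subtract $1$ for the circle. With an end, the formula follows by excision, since there are finitely many orbits $\alpha$. Orientability is that of the anti-self-duality operator \cite[Sec.~5.4]{Don}.

The non-free configurations have infinite codimension. Hence $\cB(\alpha,\kappa)$ fibers, up to homotopy, over the classifying space of a compact group of rank at most $3$, with fiber the space of framed connections. The rational cohomology of this fiber is polynomial on $b_2(W)$ classes of degree $2$ \cite[Sec.~5.1]{DK}. This gives the bound on the Betti numbers.

(b), (c) All perturbation terms are bounded in $L^\infty$. Let $W'$ be $W$ truncated along the end, or a segment of the neck, and let $\kappa'$ be the charge of the restriction to $W'$. Trajectories have non-negative charge, so $\kappa'\leq\kappa(z)$ in the first case. The Weitzenb\"ock and Chern--Weil formulas give
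\begin{multline}\label{eq:energy}
\int_{W'}|F_A|^2+|\nabla_A\Phi|^2+|\nabla_A\Psi|^2+|q-\eta^+|^2\\
\leq C_0\,\kappa'+C+C\int_{W'}\big(1+|\eta^-|^2+|\Phi|^2+|\Psi|^2\big),
\end{multline}
with positive constants independent of $\eta$ and of the length of $W'$. Here we take $W'$ to contain the support of $\eta$ or to miss it, and we use $\int F_\Theta\wedge\eta=0$.

By Lemma~\ref{lem:alg}, $|q|\geq c(|\Phi|^2+|\Psi|^2)$, so the spinor terms on the right can be absorbed. This bounds each $\kappa'$ below, hence above, and it bounds the left side. Next, pair the Weitzenb\"ock formula with $(\Phi,\Psi)$ times a test function. The curvature term is at least $|q|^2-C|q|$. So the norm of $(\Phi,\Psi)$ is a weak subsolution with bounded data in divergence form, and Moser iteration bounds it in $L^\infty$. Hence $F_A^+$ is bounded in $L^\infty$.

From here the argument is the one for holonomy-perturbed instantons \cite[Sec.~3]{Kro}, \cite[Ch.~4, 5]{Don}. By Uhlenbeck's theorems, a subsequence of the connections converges weakly in $W^{1,s}_{\mathrm{loc}}$ off a finite set, and the limit extends over this set. Each bubble point absorbs a positive integer of charge. The spinors converge by the Dirac equation, and their bounded limits extend too. The perturbation terms converge in $L^s$, so the limit is a solution and the convergence is strong. By Lemma~\ref{lem:morse}, a finite energy solution converges exponentially to a critical orbit. Convergence in the weighted norm fails only if a bubble or a non-constant trajectory splits off, and both carry positive charge.
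\end{proof}

The corresponding statements for the Seiberg--Witten equations are proved in the same way, and there is no bubbling; compare \cite{KM}.

\subsection{Discarding the degenerate solutions.}

\begin{lemma}\label{lem:gap}
Suppose that $b^+(W)>0$, and fix $\kappa$. For a suitable $\eta$, the space $\cN_0^{\leq\kappa}(W)$ has an open and closed subset containing all split solutions and no degenerate one.
\end{lemma}
\begin{proof}
Let $\omega\neq0$ be a $\mathfrak u(1)$-valued, $L^2$ harmonic, self-dual form. It decays exponentially and is exact on the end. Let $\eta$ be $r\omega$, cut off as a closed form at a distance $C\log r$ where it has size $O(1)$. Since $|\Phi|^2+|\Psi|^2\leq C(|q-\eta^+|+|\eta|)$, the left side of \eqref{eq:energy} is $O(r)$.

Take a sequence of solutions with $r\to\infty$ and divide the spinors by $\sqrt r$. Let $B$ be a ball on whose closure $\omega\neq0$. On $B$, the function $|\Phi|$ is bounded in $W^{1,2}$ and $q\to\omega$ in $L^2$. A subsequence of $|\Phi|$ converges in $L^2$ and almost everywhere to some $u\in W^{1,2}(B)$. By Lemma~\ref{lem:alg}, $u^2$ equals $c_0|\omega|$ or $3c_0|\omega|$ at almost every point. Since $u\in W^{1,2}$, a single alternative holds on all of $B$.

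The pointwise values of split configurations stay away from case (II) of that lemma, and those of degenerate configurations stay away from case (I). So for large $r$ the inequality $\int_B|\Phi|^2\leq2c_0r\int_B|\omega|$, for the unscaled spinor, defines the required subset.
\end{proof}

The proof allows us to add a small generic closed form to $\eta$. So we may also assume that the two Seiberg--Witten equations have no reducible solution on $W$.

\subsection{The class $\mu$.}\label{ss:mu}
We extend Donaldson's class $\mu(\Sigma)$ to the non-degenerate part of $\cN_V^{\leq\kappa}(W)$. For $y\in\D$ let $\ell_y$ be the Chern--Simons line \cite{RSW} of the $SU(2)$-connection on $\Sigma\times\{y\}$. The Chern--Simons integral gives these lines a connection with curvature $2\pi\rho_z$. Fix a cut-off function $\beta$ on $\D$, equal to $1$ on a smaller disk $\D'$. Subtract from the connection the convolution of $\beta(\rho_z+D)$ with the angular form of the plane.

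On $\D'\setminus D$ the result is flat, with trivial holonomy because $D$ is integral. Its parallel sections form a line. This line depends continuously on $(p,z,D)$, also in the limits of Proposition~\ref{prop:analysis}(c), since there is no bubbling over $\D'\setminus D$. Non-degenerate configurations have gauge stabilizer of order dividing $3$. So the cube of the line descends to an equivariant line bundle.

Let $\mu$ be its first Chern class, up to a constant. At a split solution the stabilizer acts on $\ell_y$ with weight a fixed non-zero multiple of $L\cdot\Sigma$. We choose the constant so that $\mu$ restricts there to $(L\cdot\Sigma)\,m$.

\section{The cohomology of the moduli spaces.}\label{sec:H}

Let $\cS_V\subset\cN_V^{\leq\kappa}(W)$ be a locally closed subset, defined by conditions independent of $V$. For $V\subset V'$, the space $\cS_V$ is the zero set of the projection $\cS_{V'}\to V'/V$. Using the Gysin maps, we set
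\[
\cH^j(\cS)=\varinjlim_V H_c^{\,j+\dim V}(\cS_V).
\]
These groups have the exact sequences (C1). A \emph{free stratum} is the set of triples with $z\in\cB(\alpha,\kappa)$ and $\deg D=i$, for fixed $\alpha,\kappa,i$. Its \emph{dimension} is the index in Proposition~\ref{prop:analysis}(a) plus $2i$.

\begin{proposition}\label{prop:stratum}
A free stratum $\cS$ of dimension $d$ has $\cH^j(\cS)\cong H_{d-j}(\cB(\alpha,\kappa);\Q)$.
\end{proposition}
\begin{proof}
The divisors of degree $i$ form a copy of $\R^{2i}$, so we may assume that $i=0$. Write $\cB=\cB(\alpha,\kappa)$, and let $\mathfrak F$ be the section defined by the equations. We first show that there are enough perturbations.

\smallskip
$(*)$ \emph{Let $z$ range over a compact family in $\cB$, and let $\sigma_z$ be a family of continuous elements of the target of $\mathfrak F$, with a common compact support. Then there is a family of admissible $p_z$ with $p_z(z)=\sigma_z$, whose $C^2$ norm near $z$ is at most $C\|\sigma_z\|$. The constant does not depend on the support.}
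\smallskip

Locally in the family, fix a graph on which $\ev_\gamma(z)$ has minimal stabilizer. It gives an equivariant frame of the target at the base point. Transport this frame along a path to $x$, and average over a narrow family of such graphs. The result is still a frame. Its derivatives in $z$ are bounded independently of $x$, because tangent vectors to $\cB$ decay exponentially transverse to the limiting orbit. Expanding $\sigma_z$ in these frames and using partitions of unity proves $(*)$.

By $(*)$, any compact subset of $\cS_V$ consists of regular points once $V$ is enlarged. So we may replace $\cS_V$ by its regular part. This is a manifold, and Poincar\'e duality turns the Gysin maps into the maps induced by inclusion. Thus
\[
\cH^j(\cS)=\varinjlim_V H_{d-j}(\cS_V^{\mathrm{reg}}/S^1;\Q).
\]
It remains to show that the projection to $\cB$ is a weak equivalence in the limit. Let $z:Q\to\cB$ be a map from a finite complex, with a lift $(p,z)$ to $\cS_V^{\mathrm{reg}}/S^1$ over a subcomplex $Q_0$. Extend $p$ over $Q$. Approximate $z$ by a family $z'$ of smooth configurations that agree with their limits outside a compact set. Then $\sigma=-(\mathfrak F+p)(z')$ has compact support, and it is as small as we like over $Q_0$. Take $p'$ from $(*)$ with $p'(z')=\sigma$, so that $(p+p',z')$ is a family of solutions.

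Over $Q_0$, the implicit function theorem for $\mathfrak F+p+up'$, $u\in[0,1]$, with the parameter varying in $V$, joins this family to the given one. Finally, enlarge $V$ so that all these solutions are regular, approximate $p'$ by a finite-dimensional family, and apply the implicit function theorem again. This extends the lift over $Q$, up to homotopy.
\end{proof}

\subsection{Products.}\label{ss:prod}
In the setting of Proposition~\ref{prop:analysis}(c), let $\cX_\infty$ be the set of pairs of points of the moduli spaces of $W_1$ and $W_2$ with total weight at most $\kappa$. Together with the spaces $\cX_T=\cN_V^{\leq\kappa}(W_T)$, it forms a space that is proper over $V\times[1,\infty]$. So by (C2), a product $x_1\times x_2$ of classes on $W_1$ and $W_2$ defines a class on $W_T$ for large $T$. Any identity that holds on $\cX_\infty$ also holds for large $T$.

The same is true after removing the degenerate points of $\cX_T$ and the pairs in $\cX_\infty$ whose first member is degenerate, since these form a closed set. The split points of the $\cX_T$ and the pairs with both members non-free then form a closed subset. So the construction also applies to this subset, and it commutes with $\delta$.

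\subsection{The abelian groups.}\label{ss:ab}
Let $\cM(W,K)$ denote the analogous spaces of \emph{irreducible} finite energy Seiberg--Witten solutions, with any limit. There is now no circle action, and there is one stratum for each critical point on $Y$. Proposition~\ref{prop:stratum} holds with the same proof. The configuration space is weakly contractible if the limit is irreducible. It is weakly equivalent to $\CP^\infty$ if the limit is reducible or $W$ is closed.

We may also let the metric and the perturbing $2$-form vary in a family $\cO\cong\R^l$, fixed outside a compact set, and shift degrees by $l$. This multiplies each configuration space by $\R^l$. By Proposition~\ref{prop:stratum} and the five lemma, the Gysin map from any point of $\cO$ is an isomorphism. We identify the groups by these maps, which are compatible with products.

Let $B\subset\cO$ be a compact oriented $k$-manifold. Suppose that, for $V=0$, there are no reducible solutions over $B$ and no solutions over $\partial B$. The Gysin image of the constant $1$ on the solutions over $B$ is a class
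\[
\theta_B(K)\in\cH^{-k}(\cM(W,K)).
\]
It is invariant under homotopies of $B$ that preserve these conditions. When $B$ is a point we write $\theta(K)$, which is independent of the point if $b^+(W)\geq2$. If $W$ is closed, $\theta_B(K)$ is the class of the parametrized moduli space in $H_*(\CP^\infty;\Q)$. We then identify it with a number.

\section{The difference element.}\label{sec:ab}

Fix a twist $(C_0,C_1)$. Let $X_i=M\cup C_i$ be homotopy $K3$ surfaces of simple type, and let $M'=M\#\,t\bCP$, with exceptional classes $E_1,\dots,E_t$. From now on, $C$ denotes a constant that \emph{depends only on the twist}, and not on $M$ or $t$. Our first lemma is a version of \cite[Cor.~1.2]{LaduProto}.

\begin{lemma}\label{lem:bounded}
If $K'=K+\sum a_iE_i$, with $K\in H^2(M)$, has $\theta(K')\neq0$ on $M'$, then $|K'^2+t|\leq C$ and $|a_i|\leq C$ for all $i$.
\end{lemma}
\begin{proof}
The dimension of each stratum of $\cM(M',K')$ is within $C$ of
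\[
\tfrac14(K'^2+t)=\tfrac14K^2-\tfrac14\textstyle\sum_i(a_i^2-1).
\]
If all these dimensions are negative then $\cH^0=0$. So this number is at least $-C$, and it suffices to show that $K^2\leq C$. Let $M^\circ$ be $M$ with $t$ balls removed. Stretching the necks of the connected sum, we see from subsection~\ref{ss:prod} that $\theta(K)\neq0$ on $M^\circ$.

Suppose that $K^2$ is so large that it is positive and all strata of $\cM(M^\circ,K)$ have positive dimension. Those with irreducible limit on $Y$ then have $\cH^0=0$. So $\cH^0(\cM(M^\circ,K))$ has dimension at most one, and it is spanned by $\theta(K)$.

The moduli spaces of $C_0$ and of the balls, reducibles included, are compact. The product with their unit classes sends $\theta(K)$ to $SW(X_0,K)$, which vanishes by simple type. On the other hand, let $B$ be a $2$-sphere of perturbations on $M^\circ$ that links the wall of reducibles once. The same product sends $U\theta_B(K)\in\cH^0$ to $\pm1$, by the wall crossing formula \cite{LL}. This is a contradiction.
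\end{proof}

By Wall's theorem in its relative form \cite{Gompf}, there is $k\geq2$ with
\[
P:=C_0\#\,k(S^2\times S^2)\cong C_1\#\,k(S^2\times S^2)\quad\text{relative to } Y .
\]
Let $Z_T$ be $M'\cup P$ with a neck of length $T$. We extend classes on $M'$ by zero over $P$. The class $e$ below plays the role of the difference element of \cite{LaduProto}.

\begin{lemma}\label{lem:difference}
There is a class $e\in\cH^{-k}(\cM(P,0))$, depending only on the twist, such that for each $K\in H^2(M')$ and all large $T$ we have, on $Z_T$,
\[
\theta(K)\times e=\pm SW(X_0\#\,t\bCP,K)\pm SW(X_1\#\,t\bCP,K).
\]
\end{lemma}
\begin{proof}
For $i=0,1$, give $P$ a metric in which $C_i$ is joined by long necks to $k$ copies of $S^2\times S^2$ of positive scalar curvature. On the $j$-th copy choose a small $2$-form $\omega_j$ with non-zero self-dual harmonic projection. Let $B_i$ be the cube of perturbations $\sum u_j\omega_j$, $|u_j|\leq1$. If $u_j\neq0$, there is no finite energy solution on the $j$-th punctured copy. By compactness there is none on $P$ over $\partial B_i$, once the necks are long. Likewise there is none on $Z_T$ for large $T$, uniformly as these necks are lengthened further.

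The parametrized moduli space of each punctured copy is a single regular reducible point. The unobstructed gluing along $S^3$ that proves the blow-up formula therefore shows that the invariant of $Z_T$ over $B_i$ is $\pm SW(X_i\#\,t\bCP,K)$; see \cite[Sec.~4.6]{Nic} and \cite{Rub}.

The complement of the wall, in the space of metrics and perturbations on $P$, has the homotopy type of $S^{k-1}$. Both $\partial B_0$ and $\partial B_1$ link the wall once. So they cobound a cylinder $B$ that avoids it. After adding dummy parameters $B$ is embedded in some $\cO$, and we set $e=\theta_B(0)$. Then $\theta(K)\times e$ is the invariant of $Z_T$ over $B$. The invariant over the $k$-cycle $B_0\cup B\cup B_1$ vanishes, because $b^+(Z_T)=k+3$.
\end{proof}

\section{Residues, and the proof of Theorem~\ref{thm:geography}.}\label{sec:res}

Let $W$ be closed, let $\kappa$ be an integer, and let $d$ be the index \eqref{eq:index}. A free stratum of $\cN^{\leq\kappa}(W)$ with charge $\kappa-i$ has dimension at most $d-4i+2i$. So all but the top one have dimension at most $d-2$. Proposition~\ref{prop:stratum} then gives $\cH^d(\cN^{\free})=H_0(\cB(\kappa);\Q)=\Q$. We define the \emph{residue} to be the connecting homomorphism
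\[
\Res_\kappa=\delta:\cH^{d-1}(\cN^{\spl})\to\cH^d(\cN^{\free})=\Q .
\]
It vanishes on classes that extend over the whole non-degenerate part.

Put $s_L=\kappa+L^2$. The divisors of degree at most $s_L$ in $\D$ form the space $\mathrm{Sym}^{s_L}(S^2)=\CP^{s_L}$. Hence, for perturbations coming from pairs of abelian ones,
\[
\cN^{\spl}=\coprod_{s_L\geq0}\cM(W,K'_L)\times\cM(W,K''_L)\times\CP^{s_L}.
\]
Let $x_L$ be the product of the classes dual to a point in the first two factors. Set
\begin{equation}\label{eq:nL}
n_L=\tfrac12\big(d(K'_L)+d(K''_L)\big)-L\cdot(K'_L-K''_L).
\end{equation}

\begin{lemma}\label{lem:residue}
Let $f$ be a homogeneous polynomial in $m$ and $\mu$.
\begin{enumerate}[(a)]
\item If $(\mu-(L\cdot\Sigma)m)^{s_L+1}$ divides $f$, then $fx_L=0$.
\item If $s_L=0$, $\deg f=n_L-1\geq0$ and $f(1,L\cdot\Sigma)\neq0$, then $\Res_\kappa(fx_L)\neq0$.
\end{enumerate}
\end{lemma}
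\begin{proof}
The class $fx_L$ depends only on the restriction of $f$ to $\{\mathrm{pt}\}\times\CP^{s_L}$. There $\mu-(L\cdot\Sigma)m$ is a multiple of the hyperplane class, by subsection~\ref{ss:mu}. This proves (a).

For (b), represent $x_L$ by a regular point $z$ of the split locus. The normal directions at $z$ are the off-diagonal part of $A$, the $L^{-1}$-component of $\Phi$, and the $L$-component of $\Psi$. The stabilizer of $z$ is a circle, which acts on all of them by one non-trivial character or its inverse. Write $\operatorname{ind}K=(K^2-\sigma)/8$. The normal part of the linearization has complex index
\[
-4L^2-(1+b^+)+\operatorname{ind}(K'_L-4L)+\operatorname{ind}(K''_L+4L)=n_L .
\]
This is positive, so there is a kernel vector, and some $\ev_\gamma$ detects it. If there is also a cokernel, add a small admissible perturbation that vanishes on split configurations and whose derivative sends this vector outside the image. This reduces the cokernel. So we may assume that the normal operator is onto.

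The parametrized moduli space is then a manifold near $z$, in which the split locus has normal space $\mathbb C^{n_L}$. The residue is the integral of $f(1,L\cdot\Sigma)m^{n_L-1}$ over the link $\CP^{n_L-1}$, and $m$ is a non-zero multiple of its hyperplane class.
\end{proof}

Now let $W$ be closed or not, with $b^+(W)\geq2$. Choose $\eta$ by Lemma~\ref{lem:gap}. The Gysin image of the characteristic function of the subset found there is a class
\[
\theta\in\cH^0(\cN^{\free}\cup\cN^{\spl}).
\]
On the split solutions of class $L$ it restricts to the image of $\theta(K'_L)\times\theta(K''_L)$. Indeed this is clear for perturbations coming from pairs of abelian ones, and the other perturbations enter only through Gysin maps.

\begin{proof}[Proof of Theorem~\ref{thm:geography}]
Let $K_1,K_2$ be the endpoints of an edge of the convex hull of the basic classes, and let $v=(K_1-K_2)/2$. We claim that $v^2\geq-1$. Suppose that $v^2\leq-2$. If $r$ is the divisibility of $v$, then $v^2\leq-2r$. Choose $L$ with $L\cdot v=-r$, and set
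\[
c_1(\fs_1)=K_1-2L,\qquad c_1(\fs_2)=K_2+2L,\qquad \kappa=-L^2 .
\]
Two basic classes with sum $K_1+K_2$ must lie on the edge. All basic classes lie on the quadric $K^2=2\chi+3\sigma$, which meets the line of the edge only in $K_1$ and $K_2$. So $\theta$ restricts to a combination of $x_L$ and $x_{L-v}$, and the coefficient of $x_L$ is non-zero.

We have $s_L=0$, $n_L=2r$ and $s_{L-v}=2r+v^2\leq0$. The intersection form is unimodular and indefinite, so there is a surface $\Sigma$ with $\Sigma^2=0$ and $v\cdot\Sigma\neq0$. Let $f=\big(\mu-((L-v)\cdot\Sigma)m\big)m^{2r-2}$. By Lemma~\ref{lem:residue}, $\Res_\kappa(f\theta)\neq0$. But $f\theta$ is defined on the whole non-degenerate part. This contradiction proves the claim.

Suppose that no edge has $v^2=-1$, and let $K$ be a vertex. Then $v^2\geq0$ gives $K\cdot K'\leq K^2$ for all adjacent vertices $K'$. So the linear function $K'\mapsto K\cdot K'$ attains its maximum over the hull at $K$. Since $-K$ is basic, $-K^2\leq K^2=2\chi+3\sigma$. Finally, $v^2=-1$ is impossible if $X$ is spin.
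\end{proof}

\section{Proof of Theorem~\ref{thm:bound}.}\label{sec:bound}

We keep the notation of section~\ref{sec:ab}. Replacing $K_2$ by $-K_2$ if necessary, we may assume that $n:=K_1\cdot K_2/2\geq0$. We will choose $t$ in terms of the twist alone, and reach a contradiction when $n$ is large in terms of the twist and $N$.

\subsection{Independent residues.}
Let $\lambda=\sum_{i=1}^t3^iE_i$. On $Z_T$ take
\[
c_1(\fs_1)=\tfrac12(K_1+K_2)-\lambda,\qquad c_1(\fs_2)=\tfrac12(K_1+K_2)+\lambda .
\]
These classes are characteristic, and both vanish on $P$. Put
\[
\nu(\kappa)=2\kappa+\tfrac12(n+\lambda^2+t).
\]
Since $K_1^2=K_2^2=0$, the index \eqref{eq:index} is $2\nu(\kappa)-4k-1$ on $Z_T$. On $M'$ it is within $C$ of $2\nu(\kappa)$, and on $P$ it is within $C$ of $4\kappa$. For $L\in H^2(M')$, \eqref{eq:KL} gives
\begin{equation}\label{eq:nu}
\nu(-L^2)=n+\tfrac t2-\tfrac14\big(K_L'^2+K_L''^2\big)-\tfrac12\,\lambda\cdot(K'_L-K''_L).
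\end{equation}

Let $\cL$ be the set of $L\in H^2(M')$ for which the numbers in Lemma~\ref{lem:difference} are non-zero for both $K'_L$ and $K''_L$. By the blow-up formula, each of these two classes is then a basic class of $X_0$ or $X_1$ plus $\sum\pm E_i$. So $|\cL|\leq N2^t$. By \eqref{eq:nu}, the numbers $L^2$, $L\in\cL$, differ by less than $3^{t+1}$.

For $\epsilon\in\{\pm1\}^t$ define $L_\epsilon$ by
\[
2L_\epsilon=\tfrac12(K_1-K_2)+\lambda+\textstyle\sum_i\epsilon_iE_i .
\]
This class is integral because $4$ divides $K_1$ and $K_2$. Its classes \eqref{eq:KL} are $K_1+\sum\epsilon_iE_i$ and $K_2-\sum\epsilon_iE_i$, so $L_\epsilon\in\cL$ by hypothesis. Write $\kappa_\epsilon=-L_\epsilon^2$. Then \eqref{eq:nu} and \eqref{eq:nL} give
\[
\nu(\kappa_\epsilon)=n+t+\textstyle\sum_i3^i\epsilon_i,\qquad n_{L_\epsilon}=\nu(\kappa_\epsilon)-k .
\]
In particular the $2^t$ integers $\kappa_\epsilon$ are distinct.

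The isotropic vectors of $H_2(M')$ do not lie in finitely many hyperplanes. So there is a surface $\Sigma\subset M'$ of square zero for which the numbers $L\cdot\Sigma$, $L\in\cL$, are distinct. Let $b=N2^t3^{t+1}$. Let $f_\epsilon$ be the polynomial of degree $b$ obtained by multiplying
\[
\prod_{L\in\cL\setminus\{L_\epsilon\}}\big(\mu-(L\cdot\Sigma)m\big)^{3^{t+1}}
\]
by a power of $m$. Put $a_\epsilon=\nu(\kappa_\epsilon)-k-1-b$, which is positive for large $n$.

On $P$, the split solutions with $L=0$ form an open subset of the non-free solutions. So $e\times e$ extends by zero to a class $\mathbf e$ of degree $-2k$ on the non-free solutions. Let $\theta$ be the class of section~\ref{sec:res} on $M'$. By Lemma~\ref{lem:difference}, for large $T$ the class $\theta\times\mathbf e$ on the split locus of $Z_T$ is a combination of the $x_L$ with $L\in\cL$ and $s_L\geq0$, and all coefficients are non-zero.

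Let $f=\sum c_\epsilon f_\epsilon$ be a non-trivial combination. Among the indices with $c_\epsilon\neq0$, take the one with the smallest $\kappa_\epsilon$. At charge $\kappa_\epsilon$, every other such index $\epsilon'$ has $s_{L_{\epsilon'}}<0$. Lemma~\ref{lem:residue}(a) kills all terms except the one containing $f_\epsilon x_{L_\epsilon}$. Part (b) then gives
\begin{equation}\label{eq:nonzero}
\Res_{\kappa_\epsilon}\big(f\theta\times m^{a_\epsilon}\mathbf e\big)\neq0\qquad\text{for all large } T .
\end{equation}
By subsection~\ref{ss:prod}, this residue is the product of $f\theta$ with the class
\[
w_\epsilon=m^{a_\epsilon}\delta\mathbf e\in\cH^{2a_\epsilon-2k+1}\big(\cN^{\free}(P)\big),
\]
up to sign. We now find an $f$ for which this product vanishes.

\subsection{The side of $P$.}
Free strata on $P$ with $4\kappa\leq2a_\epsilon-C$ have dimension less than the degree of $w_\epsilon$. By Proposition~\ref{prop:stratum} and (C1), $w_\epsilon$ therefore comes from the open set where $4\kappa>2a_\epsilon-C$. Suppose that a point of this set is paired in $\cX_\infty$ with a point of weight $\kappa'$ on $M'$. Then $\kappa'+\kappa\leq\kappa_\epsilon$, so
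\[
\nu(\kappa')\leq\nu(\kappa_\epsilon)-a_\epsilon+C\leq b+C .
\]
Define $\kappa_*$ by $\nu(\kappa_*)=b+C$, with this last constant. Let $\mathcal A$ be the non-degenerate part of $\cN^{\leq\kappa_*}(M')$. It does not depend on $\epsilon$.

If $f\theta$ restricts to zero on $\mathcal A$, it comes from the complement of $\mathcal A$. Then $f\theta\times w_\epsilon$ comes from an open set disjoint from $\cX_\infty$, and so it vanishes on $Z_T$ for large $T$. In view of \eqref{eq:nonzero}, we conclude that
\begin{equation}\label{eq:independent}
\text{the $2^t$ classes $f_\epsilon\theta$ are linearly independent in $\cH^{2b}(\mathcal A)$.}
\end{equation}

We spell out the order of the choices. The classes $\mathbf e$ and $w_\epsilon$, and the lifts just described, are represented over a bounded set in one finite-dimensional space of perturbations on $P$. The charge is bounded below there, so the weights that can occur on $M'$ are bounded above. We apply Lemma~\ref{lem:gap} with this bound to choose $\eta$ and $\theta$. We then choose the perturbations on $M'$, and last of all $T$.

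\subsection{The side of $M'$.}
First, $\theta$ restricts to zero on the split part of $\mathcal A$ if $n$ is large. Indeed, a split solution in $\mathcal A$ has $\nu(-L^2)\leq b+C$. On the other hand, if $\theta(K'_L)$ and $\theta(K''_L)$ are both non-zero, then Lemma~\ref{lem:bounded} and \eqref{eq:nu} give
\[
\nu(-L^2)\geq n-C\,3^{t+1}.
\]
These inequalities are incompatible for $n>b+C\,3^{t+2}$. By (C1), the classes $f_\epsilon\theta$ then come from $\cH^{2b}(\mathcal A^{\free})$.

Second, we bound the dimension of this group. A stratum with charge $\kappa$ and $\deg D=i$ has $\kappa+i\leq\kappa_*$. Its dimension is at most
\[
2\nu(\kappa)+2i+C\leq2b+C-2(\kappa_*-\kappa).
\]
It contributes to $\cH^{2b}$ only if this is at least $2b$, which forces $0\leq i\leq\kappa_*-\kappa\leq C$. There are finitely many critical orbits on $Y$, and each determines $\kappa$ modulo $\Z$. So at most $C$ strata contribute. By Proposition~\ref{prop:stratum}, each contributes a homology group of $\cB(\alpha,\kappa)$ of degree at most $C$. Since $b_2(M')=22+t$, Proposition~\ref{prop:analysis}(a) gives
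\[
\dim\cH^{2b}(\mathcal A^{\free})\leq C(t+25)^C .
\]
Choose $t$ with $2^t>C(t+25)^C$. For $n>b+C\,3^{t+2}$ we contradict \eqref{eq:independent}. This threshold depends only on the twist and on $N$. \qed

\section{Proof of Theorem~\ref{thm:main}.}\label{sec:corks}

Let $X$ be the Kummer surface, the resolution of $(\R^4/\Z^4)/\pm1$. Its exceptional classes $e_x$, of square $-2$, are indexed by $x\in\mathbb F_2^4$. Let $T_{ij}\subset X$ be the image of a generic translate of the $(i,j)$ coordinate torus; compare \cite{GM}. We use the two triples
\[
\mathcal T_0=\{T_{12},T_{13},T_{23}\},\qquad \mathcal T_1=\{T_{12},T_{13},T_{14}\}.
\]
The tori in each triple have square zero and are disjoint. The coordinate torus through the origin that is complementary to $T_{ij}$ gives a sphere in $X$. This sphere meets $T_{ij}$ once and misses the other two tori. Hence each triple has simply connected complement, and spans a primitive isotropic sublattice $\Lambda_0$ or $\Lambda_1$ of rank $3$ in $H_2(X)$.

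\begin{lemma}\label{lem:lattice}
No isometry of $H_2(X)$ takes $\Lambda_0$ to $\Lambda_1$.
\end{lemma}
\begin{proof}
The lattice $\Lambda_l^\perp/\Lambda_l$ is negative definite of rank $16$ and contains the $e_x$. Let $T_{ij}\in\mathcal T_l$, and let $\Pi\subset\mathbb F_2^4$ be an affine plane parallel to the $(i,j)$ coordinate plane. The torus through the points of $\Pi$ gives a sphere of class $\frac12(T_{ij}-\sum_{x\in\Pi}e_x)$. So $\frac12\sum_{x\in\Pi}e_x$ is a root of $\Lambda_l^\perp/\Lambda_l$.

For $l=0$ these planes are the faces of the two cubes $x_4=0$ and $x_4=1$. The faces of a cube span the Hamming code of length $8$, so each cube gives a copy of $-E_8$. By unimodularity, $\Lambda_0^\perp/\Lambda_0\cong-E_8\oplus-E_8$. For $l=1$, any two points of $\mathbb F_2^4$ are joined by a chain of such planes. So the root system has an irreducible component of rank $16$.
\end{proof}

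For even $a$, let $J_a$ be a knot with Alexander polynomial $u^a-1+u^{-a}$, such as the $(a,1)$-cable of the trefoil. Let $X_l(a)$ be the result of knot surgery with $J_a$ on each of the three tori of $\mathcal T_l$. By Fintushel--Stern \cite{FS,FSSix}, $X_l(a)$ is homeomorphic to $X$ and has simple type. Under the natural identification of its intersection lattice with that of $X$, its basic classes are the $27$ classes
\[
2a\sum_{T\in\mathcal T_l}\varepsilon_T\,T,\qquad \varepsilon_T\in\{-1,0,1\}.
\]
They span $\Lambda_l$ over $\Q$. By Lemma~\ref{lem:lattice}, $X_0(a)$ and $X_1(a)$ are not diffeomorphic.

Suppose that a twist $(C_0,C_1)$ relates them, and regard $\Lambda_0,\Lambda_1$ as sublattices of $H^2(M)$. They are distinct by Lemma~\ref{lem:lattice}. Both are maximal isotropic, since $b^+=3$, so they are not orthogonal. Choose $T\in\mathcal T_0$ and $T'\in\mathcal T_1$ with $T\cdot T'\neq0$ in $H^2(M)$.

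Then $T\notin\Lambda_1$ and $T'\notin\Lambda_0$. So $K_1=2aT$ is basic only for $X_0(a)$, and $K_2=2aT'$ is basic only for $X_1(a)$. Both are divisible by $4$, and $|K_1\cdot K_2|\geq4a^2$. Theorem~\ref{thm:bound} with $N=54$ gives $4a^2\leq n_0$. Hence only finitely many $a$ occur. The same argument applies to the twist with its orientation reversed. \qed

\appendix
\section{Algebraic lemma.}\label{app}

\begin{lemma}\label{lem:alg}
There is $c>0$ with $|q(\Phi,\Psi)|\geq c(|\Phi|^2+|\Psi|^2)$. There is also $c_0>0$ such that, if $q(\Phi,\Psi)=\omega\neq0$ is $\mathfrak u(1)$-valued at a point, then one of the following holds there.
\begin{enumerate}[(I)]
\item $\Phi$ and $\Psi$ take values in orthogonal lines of $E$, and $|\Phi|^2=|\Psi|^2=c_0|\omega|$.
\item $\Phi$ and $\Psi$ take values in the same line of $E$, and $|\Phi|^2=|\Psi|^2=3c_0|\omega|$.
\end{enumerate}
\end{lemma}
\begin{proof}
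Up to constants, the $\mathfrak{su}(2)$-part of $q$ is $Q(\Phi)+Q(\Psi)$ and the $\mathfrak u(1)$-part is $2R(\Phi)+R(\Psi)$. In terms of the Pauli matrices,
\[
Q(\Phi)_{ij}=\langle(\sigma_i\otimes\sigma_j)\Phi,\Phi\rangle,\qquad R(\Phi)_i=\langle(\sigma_i\otimes1)\Phi,\Phi\rangle .
\]
Using $SU(2)\times SU(2)$ and a phase, we can make $\Phi\in\mathbb C^2\otimes\mathbb C^2$ diagonal with entries $u,v\geq0$. Then $Q(\Phi)=\operatorname{diag}(2uv,-2uv,u^2+v^2)$. So $\det Q(\Phi)\leq0$, with equality exactly when $\Phi$ is decomposable.

If $Q(\Phi)=-Q(\Psi)$, both determinants must vanish. Write $\Phi=\varphi\otimes e$ and $\Psi=\psi\otimes e'$, with $|e|=|e'|=1$. Let $H:\mathbb C^2\to\R^3$ be the Hopf map. The equation becomes $H(\varphi)\otimes H(e)=-H(\psi)\otimes H(e')$. Unless both spinors vanish, there are two cases. Either $H(e')=-H(e)$ and $H(\psi)=H(\varphi)$, or $H(e')=H(e)$ and $H(\psi)=-H(\varphi)$. The $\mathfrak u(1)$-part is $3H(\varphi)$ in the first case and $H(\varphi)$ in the second. This gives (I) and (II). It also shows that $q$ vanishes only at the origin, so the inequality follows by homogeneity.
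\end{proof}

\end{document}
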